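\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title[Heat flow and contractions on surfaces]{The surfaces on which heat flow preserves majorization under contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aishwarya and Li conjectured that the image of a probability measure under a contraction of Euclidean space stays more concentrated than the original measure, in the sense of majorization, when both are subjected to the heat flow. They proved this in the plane. We settle the corresponding question for all complete Riemannian surfaces: the statement is true exactly for the Euclidean plane, the round spheres and the hyperbolic planes. On the two curved models we prove a Slepian-type inequality for functions of distances. It covers every nonincreasing radial kernel, and it also yields the area inequality for flowers of disks under arbitrary admissible rearrangements.
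\end{abstract}

\maketitle

\section{Introduction}

\subsection{Heat flow and contractions}
Let $M$ be a complete connected Riemannian manifold without boundary, with distance $d$ and heat kernel $h_t$. The heat flow of a probability measure $\mu$ is the function
\[
H_t\mu(u)=\int_M h_t(x,u)\,d\mu(x).
\]
For nonnegative integrable functions on $M$ we write $\rho\prec\sigma$, and say that $\sigma$ \emph{majorizes} $\rho$, if
\begin{equation}\label{maj}
\int_M(\rho-c)_+\le\int_M(\sigma-c)_+\qquad\text{for all }c>0.
\end{equation}
For probability densities this is the classical order which compares the integrals of all convex functions of the density. In particular, the Shannon and R\'enyi entropies of $\sigma$ are at most those of $\rho$ whenever they are defined.

A \emph{contraction} is a $1$-Lipschitz map $T\colon X\to M$ defined on a Borel set $X\subset M$. Aishwarya and Li~\cite{AL} conjectured that in $M=\E^n$ one has
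\begin{equation}\label{main_ineq}
H_t\mu\prec H_t(T_\#\mu)
\end{equation}
for every contraction $T$, every probability measure $\mu$ on its domain and every $t>0$. They proved this for $n\le2$, and in all dimensions for continuous contractions. The conjecture grew out of the entropic versions of the Kneser--Poulsen problem proposed in~\cite{AALMZ}. In~\cite{AL} the authors also suggest studying such inequalities on Riemannian manifolds, and they point out that curvature creates obstructions~\cite{CK,CH14}. This leaves the question of which manifolds satisfy~\eqref{main_ineq}.

Their planar proof follows the scheme of Bezdek and Connelly~\cite{BC}: a contraction of the plane is realized by a continuous motion in $\E^4$, and the two additional coordinates are integrated out. The same construction for the two-dimensional sphere requires three additional dimensions, which is one too many. On the sphere and in the hyperbolic plane, Gorbovickis~\cite{G} and Csik\'os and Horv\'ath~\cite{CH18} obtained inequalities for areas by means of central sets. Their results concern unions and intersections of disks, under topological hypotheses in most cases, and do not give~\eqref{main_ineq}.

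\subsection{Main results}
We answer the question in dimension two.

\begin{theorem}\label{main}
For a complete connected Riemannian surface $M$ without boundary, the following are equivalent:

(a) the relation~\eqref{main_ineq} holds for every contraction $T\colon X\to M$, every probability measure $\mu$ on $X$ and every $t>0$;

(b) it holds for every $t>0$ whenever $X$ has at most three points, $\mu$ is uniform on $X$ and $T$ preserves distances;

(c) up to scaling, $M$ is isometric to $\E^2$, $\Sp^2$ or $\Hy^2$.
\end{theorem}

The case of $\E^2$ is the theorem of~\cite{AL}. On the other two surfaces the particular form of the heat kernel plays no role. For a function $k$ of the distance, put $(\mu*k)(u)=\int k(d(x,u))\,d\mu(x)$.

\begin{theorem}\label{kernel}
Let $M$ be $\Sp^2$ or $\Hy^2$. Let $k\ge0$ be nonincreasing, with $k(d(x,\cdot))$ integrable over $M$. Then
\[
\mu*k\prec(T_\#\mu)*k
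\]
for every contraction $T\colon X\to M$ and every probability measure $\mu$ on $X$.
\end{theorem}

Theorem~\ref{kernel} comes from a comparison of two finite configurations $p=(p_1,\dots,p_N)$ and $q=(q_1,\dots,q_N)$ in $M$. Let $J$ be the interval of values of $d$. For $F\colon J^N\to\R$, put
\[
I_F(p)=\int_M F\bigl(d(p_1,u),\dots,d(p_N,u)\bigr)\,du .
\]
A \emph{mixed difference} of $F$ in the variables $i\ne j$ is a number
\[
F(r+se_i+s'e_j)-F(r+se_i)-F(r+s'e_j)+F(r),\qquad s,s'\ge0,
\]
where $e_1,\dots,e_N$ is the standard basis and all four arguments lie in $J^N$.

\begin{definition}\label{compatible}
A continuous function $F\colon J^N\to\R$ is \emph{compatible} with $(p,q)$ if, for all $i\neq j$, the product of $d(p_i,p_j)-d(q_i,q_j)$ with any mixed difference of $F$ in the variables $i,j$ is nonnegative. If $M$ is not compact, we also require that $F(r)=0$ when $\min_i r_i$ is sufficiently large.
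\end{definition}

\begin{theorem}\label{comparison}
Let $M$ be $\Sp^2$ or $\Hy^2$. If $F$ is compatible with $(p,q)$, then $I_F(p)\le I_F(q)$.
\end{theorem}

The sign condition is the one in the Gaussian comparison theorems of Slepian~\cite{Slepian} and Kahane~\cite{Kahane}. Our proof does not move the points. It adapts the argument behind \'Asgeirsson's mean value theorem for ultrahyperbolic equations~\cite{Asgeirsson}, and is described in Section~\ref{method}. The auxiliary lemmas are proved in Sections~\ref{means} and~\ref{other}.

\subsection{Corollaries}
A \emph{flower} is a set $f(B_1,\dots,B_N)$, where the $B_i$ are balls and $f$ is an expression built from $\cup$ and $\cap$ in which every variable occurs exactly once. Put $\varepsilon_{ij}=1$ if the smallest subexpression containing the variables $i$ and $j$ is a union, and $\varepsilon_{ij}=-1$ if it is an intersection.

Flowers were studied by Gordon and Meyer~\cite{GM}. The inequality below was proved by Csik\'os~\cite{Cs} for continuous monotone motions in spaces of constant curvature, and by Bezdek and Connelly~\cite{BC} for arbitrary rearrangements in $\E^2$.

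\begin{corollary}\label{flowers}
Let $M$ be $\Sp^2$ or $\Hy^2$, and suppose that
\[
\varepsilon_{ij}\bigl(d(p_i,p_j)-d(q_i,q_j)\bigr)\ge0\qquad\text{for all }i\neq j.
\]
Then, for any radii $R_i$,
\begin{multline*}
\Area f\bigl(B(q_1,R_1),\dots,B(q_N,R_N)\bigr)\\
\le\Area f\bigl(B(p_1,R_1),\dots,B(p_N,R_N)\bigr).
\end{multline*}
\end{corollary}

\begin{proof}
Replace $A\cap A'$ by $\alpha\alpha'$ and $A\cup A'$ by $\alpha+\alpha'-\alpha\alpha'$ throughout $f$. This gives a multilinear polynomial $P\colon[0,1]^N\to[0,1]$ which vanishes at the origin and is nondecreasing in each variable. The same is true for every subexpression.

Consider the smallest subexpression containing $i$ and $j$. Its value is $g=g_1g_2$ or $g=g_1+g_2-g_1g_2$, where the variable $i$ occurs only in $g_1$ and the variable $j$ only in $g_2$. With the remaining variables fixed, $P$ is a nondecreasing affine function of $g$. Hence $\varepsilon_{ij}\,\partial_i\partial_jP\le0$.

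Let $\chi_i\colon J\to[0,1]$ be continuous and nonincreasing, equal to $1$ for $r\le R_i$ and to $0$ for $r\ge R_i+\delta$. Then $F(r)=-P(\chi_1(r_1),\dots,\chi_N(r_N))$ is compatible with $(p,q)$. Apply Theorem~\ref{comparison} and let $\delta\to0$.
\end{proof}

Pure unions and pure intersections are flowers, so the corollary contains the Kneser--Poulsen inequalities on these two surfaces. See~\cite{G,CH18} for earlier cases and~\cite{BLN} for a survey.

We do not settle the conjecture of~\cite{AL} in dimensions $n\ge3$. Slicing by concentric spheres does give the following three-dimensional case.

\begin{corollary}\label{three}
Let $M$ be $\E^3$, $\Sp^3$ or $\Hy^3$, and let $o\in M$. The conclusions of Theorem~\ref{comparison} and of Corollary~\ref{flowers} (with volume in place of area) hold in $M$ if $d(o,p_i)=d(o,q_i)$ for all $i$. The conclusion of Theorem~\ref{kernel}, and in particular~\eqref{main_ineq}, holds in $M$ if $d(o,Tx)=d(o,x)$ for all $x\in X$.
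\end{corollary}

\begin{proof}
Use polar coordinates at $o$. Let $\xi_i,\eta_i\in\Sp^2$ be directions of $p_i,q_i$. By the law of cosines, the distance between two points with given polar radii is a continuous function of the angle between their directions. This function is strictly increasing, unless one of the points is $o$ or its antipode, in which case it is constant.

Fix a sphere centered at $o$. On it, the integrands of $I_F(p)$ and $I_F(q)$ are one and the same continuous function $G$, evaluated at the angles to the $\xi_i$ and to the $\eta_i$ respectively. The function $G$ is obtained from $F$ by nondecreasing substitutions in the separate variables, so its mixed differences have the same signs as those of $F$, or vanish. If $p_i$ or $p_j$ is $o$ or its antipode, the mixed differences of $G$ in $i,j$ vanish. Otherwise $\angle(\xi_i,\xi_j)-\angle(\eta_i,\eta_j)$ has the sign of $d(p_i,p_j)-d(q_i,q_j)$. Thus $G$ is compatible with $(\xi,\eta)$.

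Apply Theorem~\ref{comparison} on $\Sp^2$ and integrate over the radius. This gives $I_F(p)\le I_F(q)$. The deductions of Corollary~\ref{flowers} and Theorem~\ref{kernel} from this inequality do not depend on the dimension.
\end{proof}

\section{Description of the method}\label{method}

In this section we prove the three theorems, postponing two lemmas.

\subsection{Reduction to smooth functions}\label{smooth}
Let $\kappa=1$ for $M=\Sp^2$ and $\kappa=-1$ for $M=\Hy^2$. On $\R^3$ consider the form
\[
[x,y]=x_0y_0+\kappa(x_1y_1+x_2y_2).
\]
We identify $M$ with $\{[x,x]=1\}$, taking the sheet $x_0>0$ if $\kappa=-1$. For $x,y\in M$, the number $[x,y]$ is $\cos d(x,y)$ or $\cosh d(x,y)$, respectively.

Let $F$ be compatible with $(p,q)$. Define a continuous monotone function $\psi\colon\R\to J$ by
\[
\psi(s)=
\begin{cases}
\arccos\max(-1,\min(s,1)),&\kappa=1,\\
\operatorname{arccosh}\max(s,1),&\kappa=-1,
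\end{cases}
\]
and put $\varphi(s)=F(\psi(s_1),\dots,\psi(s_N))$. The same monotone substitution is made in all variables, so the signs of mixed differences are preserved. They are also preserved by convolution with a nonnegative mollifier.

The mollified functions converge locally uniformly. For $\kappa=-1$ they all vanish once $\min_i s_i$ exceeds a common bound, so the integrals below are taken over a fixed compact set. It therefore suffices to prove $I(p)\le I(q)$ for
\[
I(p)=\int_M\varphi\bigl([p_1,u],\dots,[p_N,u]\bigr)\,du,
\]
where $\varphi\in C^\infty(\R^N)$ satisfies
\begin{equation}\label{sign}
\kappa\bigl([p_i,p_j]-[q_i,q_j]\bigr)\,\partial_i\partial_j\varphi\le0\qquad\text{for all }i,j,
\end{equation}
and, if $\kappa=-1$, vanishes when $\min_i s_i$ is large. The terms with $i=j$ in~\eqref{sign} are zero.

\subsection{Means over two copies of the surface}
For $x,y\in\R^3$ put $s_i(x,y)=[p_i,x]+[q_i,y]$, and define
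\begin{align*}
\Phi(x,y)&=\varphi(s(x,y)),\\
\Psi(x,y)&=\sum_{i,j}\bigl([p_i,p_j]-[q_i,q_j]\bigr)(\partial_i\partial_j\varphi)(s(x,y)).
\end{align*}
For $a,b>0$ let
\begin{align*}
w(a,b)&=ab\int_M\int_M\Phi(au,bv)\,du\,dv,\\
S(a,b)&=ab\int_M\int_M\Psi(au,bv)\,du\,dv.
\end{align*}
By~\eqref{sign}, we have $\kappa S\le0$. The next lemma, proved in Section~\ref{means}, shows that $w$ solves a wave equation with source $S$, and that $I(p)$ and $I(q)$ occur among its boundary data.

\begin{lemma}[Wave lemma]\label{wave}
The function $w$ is smooth for $a,b>0$, and
\[
w_{aa}-w_{bb}=S.
\]
Its first derivatives extend continuously to $(1,0)$ and $(0,1)$, and the following holds.

(i) If $M=\Sp^2$, then $w_a(1,0)=w_b(0,1)=0$ and
\[
w_b(1,0)=4\pi I(p),\qquad w_a(0,1)=4\pi I(q).
\]

(ii) If $M=\Hy^2$, then $w(a,b)=0$ for large $a+b$, and
\[
w_b(1,0)=-2\pi I(p),\qquad w_a(0,1)=-2\pi I(q).
\]
\end{lemma}

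\subsection{Integration along characteristics}

\begin{proof}[Proof of Theorem~\ref{comparison}]
By Lemma~\ref{wave}, the derivative of $w_a+w_b$ along the vector $(1,-1)$ equals $S$, and so does the derivative of $w_a-w_b$ along $(1,1)$. Integration over the segment from $(0,1)$ to $(1,0)$ gives
\begin{equation}\label{segment}
(w_a+w_b)(1,0)-(w_a+w_b)(0,1)=\int_0^1S(\lambda,1-\lambda)\,d\lambda .
\end{equation}
For $M=\Sp^2$ the left side is $4\pi(I(p)-I(q))$, and $S\le0$. This proves the spherical case.

For $M=\Hy^2$ the left side of~\eqref{segment} also contains the terms $w_a(1,0)$ and $w_b(0,1)$, which need not vanish. We eliminate them with two more characteristics. Since $w$ vanishes far away,
\begin{align}
-(w_a-w_b)(1,0)&=\int_0^\infty S(1+\lambda,\lambda)\,d\lambda,\label{ray1}\\
-(w_a-w_b)(0,1)&=\int_0^\infty S(\lambda,1+\lambda)\,d\lambda.\label{ray2}
\end{align}
The left sides of \eqref{segment}, \eqref{ray1} and \eqref{ray2} add up to $2w_b(1,0)-2w_a(0,1)$. Therefore
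\begin{multline*}
4\pi\bigl(I(q)-I(p)\bigr)=\int_0^1S(\lambda,1-\lambda)\,d\lambda\\
+\int_0^\infty\bigl(S(1+\lambda,\lambda)+S(\lambda,1+\lambda)\bigr)\,d\lambda .
\end{multline*}
In this case $S\ge0$, and the proof is complete.
\end{proof}

\subsection{From configurations to measures}

\begin{proof}[Proof of Theorem~\ref{kernel}]
Fix $c>0$. First suppose that $k$ is continuous with bounded support and that $\mu=\sum_{i=1}^Nm_i\delta_{p_i}$. Put $q_i=Tp_i$ and
\[
F(r)=\Bigl(\sum_i m_ik(r_i)-c\Bigr)_+ .
\]
Increasing any $r_i$ does not increase the sum, and the function $z\mapsto(z-c)_+$ is convex. Hence all mixed differences of $F$ are nonnegative. Also, $F$ vanishes when all $r_i$ lie beyond the support of $k$. Since $T$ is a contraction, $F$ is compatible with $(p,q)$. The inequality $I_F(p)\le I_F(q)$ is exactly~\eqref{maj} for $\mu*k$ and $(T_\#\mu)*k$.

We pass to the general case using the fact that $\rho\mapsto\int(\rho-c)_+$ is $1$-Lipschitz on $L^1(M)$. Keep $k$ as above and let $\mu$ be arbitrary. The map $K(x)=k(d(x,\cdot))$ is continuous from $M$ to $L^1(M)$ and has constant norm. Partition $X$ into countably many Borel sets on each of which $K$ and $K\circ T$ oscillate by at most $\delta$. Choose finitely many of them of total mass at least $1-\delta$. Move the mass of each chosen set to one of its points, and move the remaining mass to one point of $X$. This changes each of the two convolutions by $O(\delta)$ in $L^1(M)$, and the resulting measure has finite support. So the inequality holds for $\mu$.

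Finally, a general $k$ is almost everywhere the increasing limit of continuous nonincreasing kernels $k_n\ge 0$ with bounded support. For any probability measure $\nu$, the $L^1$ norm of $\nu*k-\nu*k_n$ equals $\int_M(k-k_n)(d(x,u))\,du$, which tends to zero.
\end{proof}

The converse direction of Theorem~\ref{main} rests on the following lemma, proved in Section~\ref{other}.

\begin{lemma}[Rigidity lemma]\label{rigidity}
Let $M$ be a complete connected Riemannian surface without boundary. Suppose that $H_t\mu$ and $H_t(T_\#\mu)$ have equal $L^2$ norms and equal $L^3$ norms whenever $t>0$, the measure $\mu$ is uniform on a set of at most three points, and $T$ preserves distances on this set. Then $M$ is simply connected and has constant curvature.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (a) implies (b).

Assume (b). The inverse of a distance-preserving map also preserves distances, so~\eqref{maj} is an equality for the two heat flows. For $z\ge0$ and $m=2,3$ we have
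\[
z^m=m(m-1)\int_0^\infty(z-c)_+\,c^{m-2}\,dc.
\]
Thus the hypothesis of Lemma~\ref{rigidity} holds, and (c) follows.

Assume (c). Scaling the metric only reparametrizes time and multiplies densities by a constant. On $\Sp^2$ and $\Hy^2$ the heat kernel is a nonincreasing function of the distance~\cite{CY}, so Theorem~\ref{kernel} gives (a). In $\E^2$, extend $T$ to a $1$-Lipschitz map of the plane by Kirszbraun's theorem. Aishwarya and Li~\cite{AL} proved that for such a map
\[
\int U(H_t\mu)\le\int U(H_t(T_\#\mu))
\]
for every probability measure $\mu$, every $t>0$ and every convex $U$ with $U(0)=0$. Taking $U(z)=(z-c)_+$ gives (a).
\end{proof}

\subsection{Higher dimensions}
For $M=\Sp^n$ or $\Hy^n$, the natural replacement for the factor $ab$ in the definition of $w$ is $(ab)^{n/2}$. The wave equation then acquires the term
\[
-\frac{n(n-2)}4\Bigl(\frac1{a^2}-\frac1{b^2}\Bigr)w ,
\]
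which has no fixed sign. Its absence for $n=2$ is what allows us to integrate along characteristics only. Our argument therefore does not extend as it stands to $n\ge3$.

\section{Notation}

We write $\Delta_M$ for the Laplace--Beltrami operator, and normalize the heat equation as $\partial_t=\Delta_M$. Integrals over $M$ are taken with respect to Riemannian area. In the model of Subsection~\ref{smooth} we put
\[
L=\partial_0^2+\kappa(\partial_1^2+\partial_2^2).
\]
The symbols $L_x$ and $L_y$ denote this operator acting in the indicated variable. We let $C$ be the closure of $\{au:a>0,\ u\in M\}$. It is $\R^3$ in the spherical case and the closed future cone in the hyperbolic case. Finally, $e_\theta=(\cos\theta,\sin\theta)$.

\section{Means over spheres and hyperboloids}\label{means}

The goal of this section is to prove Lemma~\ref{wave}. We begin with a single vector variable.

\subsection{One variable}
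Let $g\in C^\infty(\R^3)$. If $\kappa=-1$, assume that $g(x)=0$ for all $x\in C$ with $x_0$ large. Put
\[
Ag(b)=b\int_M g(bv)\,dv,\qquad b>0.
\]

\begin{lemma}\label{onevariable}
We have $(Ag)''=A(Lg)$. The functions $Ag$ and $(Ag)'$ extend continuously to $b=0$, and
\[
(Ag)'(0)=
\begin{cases}
4\pi g(0),&\kappa=1,\\
-2\pi g(0),&\kappa=-1.
\end{cases}
\]
If $g$ depends smoothly on a parameter, with a locally uniform support bound when $\kappa=-1$, then $Ag$ and its first derivatives in $b$ and in the parameter are jointly continuous up to $b=0$.
\end{lemma}

\begin{proof}
In the coordinates $x=bv$,
\[
L=\partial_b^2+\frac2b\,\partial_b+\frac{\kappa}{b^2}\,\Delta_M .
\]
The function $v\mapsto g(bv)$ has compact support in $M$, so the last term integrates to zero. With $m(b)=\int_Mg(bv)\,dv$ we obtain
\[
A(Lg)=bm''+2m'=(bm)''.
\]

For $\kappa=1$ the defining formula for $Ag$ is smooth across $b=0$, and the remaining assertions are immediate.

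Let $\kappa=-1$. Write $v=(\cosh r,\sinh r\,e_\theta)$ and substitute $\tau=b\cosh r$. Then $b\,dv=d\tau\,d\theta$, and
\begin{equation}\label{cone}
Ag(b)=\int_b^\infty\gamma(\tau,\tau^2-b^2)\,d\tau,\qquad
\gamma(\tau,\sigma)=\int_0^{2\pi}g(\tau,\sqrt\sigma\,e_\theta)\,d\theta .
\end{equation}
By Green's formula in the plane,
\[
\gamma_\sigma(\tau,\sigma)=\frac1{2\sigma}\int_{|z|\le\sqrt\sigma}(\partial_1^2+\partial_2^2)g(\tau,z)\,dz,
\]
so $\gamma_\sigma$ is continuous up to $\sigma=0$. The range of $\tau$ contributing to~\eqref{cone} is bounded. Hence
\begin{equation}\label{cone2}
(Ag)'(b)=-2\pi g(b,0,0)-2b\int_b^\infty\gamma_\sigma(\tau,\tau^2-b^2)\,d\tau .
\end{equation}
Formulas~\eqref{cone} and~\eqref{cone2} are continuous up to $b=0$ and give $(Ag)'(0)=-2\pi g(0)$. They also give the joint continuity, since derivatives in the parameter can be taken under the integral in~\eqref{cone}.
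\end{proof}

\subsection{Two variables}

\begin{proof}[Proof of Lemma~\ref{wave}]
We first check the support condition for $\kappa=-1$. For $z\in M$ and $x\in C$,
\[
[z,x]\ge\Bigl(z_0-\sqrt{z_1^2+z_2^2}\Bigr)x_0,
\]
and the coefficient of $x_0$ is positive. So there is $\delta>0$ such that $s_i(x,y)\ge\delta(x_0+y_0)$ on $C\times C$ for all $i$. Consequently $\Phi$ and all its derivatives vanish on $C\times C$ when $x_0+y_0$ is large. Since $u_0,v_0\ge1$ for $u,v\in M$, we have $w=0$ for large $a+b$.

In both geometries we may therefore differentiate under the integral sign for $a,b>0$, and apply Lemma~\ref{onevariable} in either variable. The chain rule gives
\[
L_x\Phi=\sum_{i,j}[p_i,p_j]\,\partial_i\partial_j\varphi,\qquad
L_y\Phi=\sum_{i,j}[q_i,q_j]\,\partial_i\partial_j\varphi .
\]
Thus $(L_x-L_y)\Phi=\Psi$, and the first assertion of Lemma~\ref{onevariable} yields $w_{aa}-w_{bb}=S$.

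To study $w$ near $(1,0)$, write
\[
w(a,b)=a\int_M A\bigl(\Phi(au,\cdot)\bigr)(b)\,du .
\]
For $a$ near $1$, only $u$ in a fixed compact set contribute. By Lemma~\ref{onevariable}, $w_a$ and $w_b$ are continuous up to $b=0$. Moreover, $w_b(1,0)$ is $4\pi$ (for $\kappa=1$) or $-2\pi$ (for $\kappa=-1$) times
\[
\int_M\Phi(u,0)\,du=I(p).
\]
For $\kappa=1$ we also have $w(a,0)=0$ for all $a$, so $w_a(1,0)=0$. Exchanging the roles of $p$ and $q$ gives the assertions at $(0,1)$.
\end{proof}

\section{The remaining surfaces}\label{other}

Here we prove Lemma~\ref{rigidity}. Obstructions of a similar kind for volumes of balls are due to Csik\'os and Kunszenti-Kov\'acs~\cite{CK} and Csik\'os and Horv\'ath~\cite{CH14}, and for the elliptic space to Csik\'os and Moussong~\cite{CM}.

We use the semigroup identity and the following standard facts.
\begin{enumerate}
\item On a surface with Gauss curvature $\mathcal K$,
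\[
h_t(x,x)=\frac1{4\pi t}\Bigl(1+\frac{\mathcal K(x)}3\,t+O(t^2)\Bigr)\qquad\text{as }t\to0;
\]
see~\cite{MS}. The expansion is local, so compactness is not needed.
\item On a real analytic Riemannian manifold, solutions of the heat equation are real analytic in the space variable.
\item On a compact manifold, $-4t\log h_t(x,y)\to d(x,y)^2$ uniformly as $t\to0$~\cite{Varadhan}.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{rigidity}]
We use sets of one, two and three points in turn.

\emph{Step 1: the curvature is constant.} We have $\|H_t\delta_x\|_2^2=h_{2t}(x,x)$. By hypothesis this does not depend on $x$, and fact (1) shows that $\mathcal K$ is constant.

\emph{Step 2: $M$ is simply connected or is a projective plane.} For $\mu=\frac12(\delta_x+\delta_y)$,
\[
\|H_t\mu\|_2^2=\tfrac14\bigl(h_{2t}(x,x)+h_{2t}(y,y)+2h_{2t}(x,y)\bigr).
\]
Hence, for each $t$, the value $h_t(x,y)$ depends only on $d(x,y)$.

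Let $\Pi\colon\widetilde M\to M$ be the universal covering. Up to scaling, $\widetilde M$ is $\E^2$, $\Sp^2$ or $\Hy^2$. Fix $\tilde x\in\widetilde M$ and put $x=\Pi(\tilde x)$. The function $z\mapsto h_t(x,\Pi(z))$ is real analytic by fact (2). Near $\tilde x$ it is invariant under the rotations about $\tilde x$, so it is invariant under them on all of $\widetilde M$.

As $t\to0$, this function converges to the counting measure of the fiber $\Pi^{-1}(x)$, when tested against continuous functions with compact support. So the fiber is invariant under all rotations about $\tilde x$. Being discrete, it consists of their fixed points, namely $\tilde x$ and possibly, on the sphere, the antipode of $\tilde x$. Since $\tilde x$ was arbitrary, either the covering is trivial or $M$ is $\RP^2$ with a metric of constant curvature.

\emph{Step 3: the projective plane is excluded.} Normalize the curvature to be $1$, and let $\mu$ be uniform on a triple $x_1,x_2,x_3$. Expand $\int(H_t\mu)^3$. The space $\RP^2$ is two-point homogeneous, so every term involving at most two of the points is determined by their distance. By hypothesis, the remaining term
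\[
\int_M h_t(x_1,u)\,h_t(x_2,u)\,h_t(x_3,u)\,du
\]
is also determined by the three mutual distances. By fact (3), $-4t$ times its logarithm tends to
\[
m(x_1,x_2,x_3)=\min_{u\in M}\sum_{i=1}^3d(x_i,u)^2 .
\]
So $m$ depends only on the mutual distances. We give two triples with all mutual distances equal to $\pi/3$ and different values of $m$.

The first triple is equally spaced on a projective line, which has length $\pi$. Projecting $u$ to a nearest point of this line does not increase any of the three distances, so we may minimize over the line. If $u$ is on the line at distance $s\le\pi/6$ from the nearest $x_i$, the sum is
\[
s^2+(\pi/3-s)^2+(\pi/3+s)^2\ge\frac{2\pi^2}9 .
\]

The second triple is the image of the vertices of an equilateral spherical triangle with side $\pi/3$. The circumradius $R$ of this triangle satisfies $\sin R=1/\sqrt3$, so $R<\pi/4$. Taking $u$ to be its center, we get
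\[
m\le3R^2<\frac{3\pi^2}{16}<\frac{2\pi^2}9 .
\]
This contradiction excludes $\RP^2$ and completes the proof.
\end{proof}

\end{document}
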